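\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}

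\title{Polynomial Bounds for Non-Linear Sylvester-Gallai\\ Configurations and Depth-4 Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a robust non-linear Sylvester-Gallai theorem with polynomial bounds. Let $F_1,\dots,F_m$ be pairwise non-associate irreducible forms of degree at most $d$ over an algebraically closed field of characteristic $0$. Suppose that for every $j$, at least $\delta(m-1)$ indices $i\ne j$ satisfy $\prod_{l\neq i,j}F_l\in\rad(F_i,F_j)$. We show that
\[ \trdeg(F_1,\dots,F_m)\le 500\,d^6/\delta , \]
and we give examples of transcendence degree at least $(d+1)/(4\delta)$. In particular, the radical configurations of Oliveira and Sengupta and the product configurations of Garg, Oliveira and Sengupta span a space of dimension $d^{O(d)}$.

We also prove the rank bound that motivated these questions. In characteristic $0$, every simple and minimal depth-4 identity with top fan-in $k$ and bottom degree $d$ has transcendence degree at most $20d^3k^{14}$. This confirms the characteristic $0$ case of a conjecture of Beecken, Mittmann and Saxena, and gives deterministic polynomial-time black-box identity testing of $\Sigma^k\Pi\Sigma\Pi^d$ circuits for all constants $k$ and $d$.
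\end{abstract}

\tableofcontents

\section{Introduction}

The Sylvester-Gallai (SG) theorem says that finitely many points of the real plane, not all collinear, determine a line containing exactly two of them. Its complex and robust versions \cite{K86,BDWY11,DSW14} have a common conclusion: a finite set with many collinear triples lies in a space of small dimension. Gupta \cite{G14} asked whether this persists when linear forms are replaced by forms of bounded degree, and linear dependence by radical membership.

Let $\K$ be an algebraically closed field of characteristic $0$, and let $S=\K[x_1,\dots,x_N]$.

\begin{definition}[Robust product and radical configurations]\label{def:sg}
Let $d\ge1$ and $0<\delta\le1$. Let $\cF=\{F_1,\dots,F_m\}\subset S$ consist of pairwise non-associate irreducible forms of degree at most $d$. An index $i\neq j$ is a \emph{partner} of $j$ if
\[ \prod_{l\ne i,j}F_l\in\rad(F_i,F_j). \]
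We call $\cF$ a \emph{$(\delta,d)$-product SG configuration} if every $j$ has at least $\delta(m-1)$ partners. We call it a \emph{$(\delta,d)$-radical SG configuration} if this holds when partners must satisfy the stronger condition that a single $F_l$, with $l\ne i,j$, lies in $\rad(F_i,F_j)$.
\end{definition}

Oliveira and Sengupta \cite{OS24} proved that a $(1,d)$-radical configuration spans a space of dimension at most some function $\lambda(d)$. This settled Gupta's conjecture that the transcendence degree is bounded. Garg, Oliveira and Sengupta \cite{GOS25a} extended the theorem to $(1,d)$-product configurations. These bounds come from recursions through the functions in the Ananyan-Hochster proof of Stillman's conjecture, and they are not given in closed form. For $\delta<1$, the non-linear results that we know of concern radical configurations of quadratics \cite{GOS22,PS22}.

Our first theorem covers every $d$ and $\delta$, with a polynomial bound.

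\begin{theorem}[Robust Product Sylvester-Gallai Theorem]\label{thm:sg}
Every $(\delta,d)$-product SG configuration $\cF$ satisfies
\[ \trdeg(\cF)\le \frac{500\,d^6}{\delta}
\qquad\text{and}\qquad
\dim\spn_\K(\cF)\le\Big(\frac{501\,d^6}{\delta}\Big)^{d}. \]
\end{theorem}

Thus one may take $\lambda(d)=d^{O(d)}$. In the other direction, Example~\ref{ex:linear} gives $(\delta,d)$-radical configurations of transcendence degree at least $(d+1)/(4\delta)$. The example in \cite{OS24} has span of dimension $\Omega(\log d)$. So the largest transcendence degree is $d^{\Theta(1)}$ for $\delta=1$, and the dependence on $\delta$ in our first bound is optimal. Example~\ref{ex:span} shows that the dimension of the span has no bound polynomial in $d$ and $1/\delta$ together.

We do not determine the optimal exponent of $d$, which lies between $1$ and $6$. We also leave open whether the dimension of the span is polynomial in $d$ when $\delta=1$.

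\subsection{Polynomial Identity Testing and the rank conjecture}

Non-linear SG theorems were proposed as steps towards Polynomial Identity Testing (PIT) for $\Sigma^k\Pi\Sigma\Pi^d$ circuits. These are expressions
\[ T_1+\dots+T_k,\qquad T_i=\prod_{j=1}^{s}f_{ij},\qquad \deg f_{ij}\le d, \]
where the $f_{ij}$ need not be homogeneous. The circuit is an \emph{identity} if the sum is zero. It is \emph{simple} if $\gcd(T_1,\dots,T_k)=1$, and \emph{minimal} if no non-empty proper subsum is zero. Its \emph{rank} is the transcendence degree of the set $\{f_{ij}\}$.

Beecken, Mittmann and Saxena \cite[Conjecture 28]{BMS13} conjectured that in characteristic $0$ the rank of a simple and minimal identity is bounded by a polynomial in $d$ and $k$. Bounds independent of $s$ and $N$ were known for $d=1$ \cite{KS09,SS13}, for $k=3$ \cite{PS21,GOS25b}, and for $d=2$ \cite{GOSSS26}. We prove the conjectured bound for all $k$ and $d$.

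\begin{theorem}[Rank bound for depth-4 identities]\label{thm:rank}
Let $k\ge2$ and $d\geq 1$. Over a field of characteristic $0$, every simple and minimal $\Sigma^k\Pi\Sigma\Pi^d$ identity has rank at most $20\,d^3k^{14}$. Its factors $f_{ij}$ span a space of dimension at most $(21\,d^3k^{14})^d$.
\end{theorem}

For $k\ge3$ the rank can be $(k-1)d$: add $k-1$ monomials of degree $d$ in disjoint variables, and subtract their sum, taken as a single factor. We make no claim about the positive characteristic part of the conjecture.

In characteristic $0$, it is shown in \cite{BMS13} (Theorem~3 of the arXiv version) that if all simple and minimal identities with parameters $k,s,d$ have rank less than $r$, then circuits with these parameters have a deterministic black-box identity test running in time $\mathrm{poly}(drsN)^{rkd^2}$. This gives the following consequence.

\begin{corollary}\label{cor:pit}
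In characteristic $0$ there is a deterministic black-box identity test for $\Sigma^k\Pi\Sigma\Pi^d$ circuits running in time $(dksN)^{O(d^5k^{15})}$. This is polynomial for all constants $k$ and $d$.
\end{corollary}

\subsection{Main technical results \& overview of proofs}

Both proofs restrict the polynomials to a small linear space through the generic point $x$, and then differentiate with respect to $x$. They are independent of each other, and neither uses strong algebras.

\paragraph{I. Generic plane sections.}
On a generic plane each $F_j$ becomes a curve. The gradients of the coefficients of this curve span a space $V_j$ of dimension at most $d^2$, and $\trdeg(\cF)\le\dim\sum_jV_j$. A point of the plane has only two coordinates, so three curves through one point force a linear dependency among their spaces. After dividing by a subspace of small dimension, we choose an inner product in which most pairs $V_i,V_j$ are nearly orthogonal. Then most remaining curves meet many of their partners inside a set of only $O(d^2)$ points. A multiplicative relation shows that such a curve is determined by $O(d^2)$ of those partners.

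\paragraph{II. Families of lines.}
For an identity, we look for a family of lines through $x$, of small codimension, whose members meet the hypersurfaces $f_{ij}=0$ in few points. Such a family forces small transcendence degree (Lemma~\ref{lem:direction}).

\paragraph{III. Shortening a relation.}
Suppose instead that a line meets these hypersurfaces in a large number $M$ of points. Then the degrees of the syzygies of the $T_i$ on this line have a gap of order $M/k^3$. We extend the line to a ruled surface whose rulings through the intersection points stay inside the corresponding hypersurfaces. This imposes only $dM$ conditions.

Motion along the rulings cannot carry a syzygy across the gap. As a result there is a shorter linear relation among the $T_i$ whose coefficients are constant to high order along the rulings. A second dimension count and a flecnode-type criterion show that they are exactly constant. This is our main technical result, Proposition~\ref{prop:key}. Each use of it costs codimension at most $4d^2k^6$, the costs add, and at most $k-2$ uses are needed.

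\subsection{Related Work}

\paragraph{Sylvester-Gallai problems.}
The radical theorem was first proved for quadratics by Shpilka \cite{S20}, and then for cubics in \cite{OS22}. The inner product in step~I is an instance of the isotropic position of Barthe and Forster \cite{Bar98,For02}; see \cite{BCCT08} for subspaces. Scaling arguments of this kind underlie the linear and subspace SG theorems in \cite{BDWY11,DSW14,DH16,DGOS18}. The last of these papers also studies infinitesimal motions of configurations and incidences among curves.

\paragraph{Progress on PIT.}
Dutta, Dwivedi and Saxena \cite{DDS21} gave a quasi-polynomial time test for constant $k$ and $d$. The polynomial-time results of \cite{PS21,GOS25b,GOSSS26} go through SG-type theorems; see \cite{KST26} for further recent work. For $d=1$, the known rank bounds \cite{SS13,DSW14} are sharper than ours.

\paragraph{Differential methods.}
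Pereira and Yuzvinsky \cite{PY08} treated the case $k=3$, $d=1$ using the Gauss map of a foliation, and their argument suggested our approach. The gap in step~III plays the role of the Wronskian in the $abc$ theorems of Brownawell-Masser and Voloch \cite{BM86,Vol85}. The existence of the ruled surface is the dimension count in Tsen's theorem. Lemma~\ref{lem:flecnode} is a variant of the Monge-Salmon-Cayley theorem and of Landsberg's generalization \cite{Lan99}; a related argument appears in \cite{BR21}. Focal points of families of lines are classical. We prove all the versions that we use.

\subsection{Organization}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:sg} gives the examples and studies plane sections. Section~\ref{sec:lines} develops the tools concerning lines, and Section~\ref{sec:key} proves the main technical result. Section~\ref{sec:main} proves Theorems~\ref{thm:sg} and~\ref{thm:rank}. Two standard lemmas are proved in the appendix.

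\section{Notations and Conventions}\label{sec:notation}

We write $[n]=\{1,\dots,n\}$. Degree bounds may be real numbers. For real $e\ge0$, the univariate polynomials of degree at most $e$ form a space of dimension greater than $e$. The codimension of a closed subset of affine $N$-space is $N$ minus the largest dimension of a component.

Let $\B$ be a field of characteristic $0$ with commuting derivations $\partial_1,\dots,\partial_N$. For $g\in\B$, the gradient $\partial g$ is the row vector $(\partial_1g,\dots,\partial_Ng)$. For a column vector $v\in\B^N$, we let $\partial v$ be the matrix with rows $\partial v_1,\dots,\partial v_N$. We put
\[ D^bg(v^{(1)},\dots,v^{(b)})=\sum_{i_1,\dots,i_b}(\partial_{i_1}\cdots\partial_{i_b}g)\,v^{(1)}_{i_1}\cdots v^{(b)}_{i_b}, \]
and we write $D^bg(v)$ when all the arguments equal $v$. We use three standard facts.

\begin{enumerate}
\item[(D1)] Let $\xi$ be a vector of $N$ nilpotent elements of a commutative $\B$-algebra, or let $\xi=tv\in\B[[t]]^N$. The \emph{Taylor map} $g\mapsto\sum_\alpha(\partial^\alpha g)\,\xi^\alpha/\alpha!$ is a ring homomorphism.
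\item[(D2)] Derivations extend uniquely to algebraic extensions. For a subspace $K\subset\B^N$, the set $\{g:\partial g\in K\}$ is a subfield that is algebraically closed in $\B$.
\item[(D3)] The transcendence degree over $\K$ of a subset of $\overline{\K(x_1,\dots,x_N)}$ equals the rank of its gradients with respect to $x_1,\dots,x_N$.
\end{enumerate}

\section{Sylvester-Gallai Configurations}\label{sec:sg}

\subsection{Examples}

\begin{example}[Large transcendence degree]\label{ex:linear}
In the variables $x_0,\dots,x_d$, put
\[ H_l=\sum_{i=0}^d(1+li)\prod_{j\ne i}x_j\qquad(l=0,1,2). \]
Each $H_l$ is irreducible, since it is linear in $x_0$ with coprime coefficients. Every $H_l$ lies in $(x_i,x_j)$ for $i\ne j$. The three forms $H_l$ are non-zero and proportional modulo any $x_i$, and $H_0+H_2=2H_1$. Hence $\{x_0,\dots,x_d,H_0,H_1,H_2\}$ is a $(1,d)$-radical configuration of transcendence degree $d+1$.

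The union of $q=\max(1,\lfloor1/(2\delta)\rfloor)$ copies in disjoint variables is a $(\delta,d)$-radical configuration. Its transcendence degree is $q(d+1)\ge(d+1)/(4\delta)$.
\end{example}

\begin{example}[Large span]\label{ex:span}
Let $n\ge2$, and let $L\ge4$ be even. For $u\in[L]^n$ put $F_u=yz^{|u|-1}-x_1^{u_1}\cdots x_n^{u_n}$, where $|u|=\sum u_i$. These forms are irreducible and linearly independent.

If $u$, $u'$ and $u''=2u'-u$ lie in $[L]^n$, then $F_{u''}$ vanishes at the common zeros of $F_u$ and $F_{u'}$. One checks this separately where $zx_1\cdots x_n$ is non-zero and where it is zero. Each $u$ has $(L/2)^n-1\ge2^{-n-1}L^n$ such partners $u'\ne u$. So we have a $(\delta,d)$-radical configuration with $\delta=2^{-n-1}$ and $d=nL$, whose span has dimension $(d/n)^n$.
\end{example}

\subsection{Generic plane sections}\label{sec:planes}

In this subsection $\K=\C$, $N\ge3$, and $F_1,\dots,F_m$ are pairwise non-associate irreducible forms of degree at most $d$. Let $v,v'$ be two further vectors of $N$ indeterminates. Let $\LL$ be the algebraic closure of $\C(x,v,v')$, with the derivations $\partial_i=\partial/\partial x_i$. Put
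\[ f_j(s,t)=F_j(x+sv+tv')\in\LL[s,t], \]
and let $C_j\subset\LL^2$ be the curve $f_j=0$. By Bertini's theorem $f_j$ is irreducible. The leading forms $F_j(sv+tv')$ are pairwise coprime, because a generic line misses a set of codimension two. So the curves are distinct, and no two of them meet at infinity.

Let $V_j\subset\LL^N$ be the span of the gradients of the coefficients of $f_j$. The coefficients of the leading form have gradient zero, so $\dim V_j\le\binom{d+1}2\le d^2$. The constant coefficient is $F_j(x)$, so by (D3),
\begin{equation}\label{eq:trdeg}
\trdeg(F_1,\dots,F_m)\le\dim(V_1+\dots+V_m).
\end{equation}

For $p=(p_1,p_2)\in C_j$, let $\nu_j(p)\in V_j$ be obtained by replacing each coefficient of $f_j$ by its gradient and then evaluating at $p$. Differentiating $f_j(p)=0$ gives
\begin{equation}\label{eq:point}
\nu_j(p)+\frac{\partial f_j}{\partial s}(p)\,\partial p_1+\frac{\partial f_j}{\partial t}(p)\,\partial p_2=0 .
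\end{equation}
Thus $\nu_j(p)$ lies in $W_p:=\spn(\partial p_1,\partial p_2)$, which has dimension at most $2$.

Given a subspace $K\subset\LL^N$, we say that $C_j$ is \emph{fixed} if $V_j\subset K$. Equivalently, $f_j$ has its coefficients in the field $\E_K=\{g\in\LL:\partial g\in K\}$, which is algebraically closed by (D2).

\begin{lemma}\label{lem:fixed}
Let $K\subset\LL^N$ be a subspace.
\begin{enumerate}
\item If $C_j$ is not fixed, then $\nu_j(p)\in K$ for at most $d^2$ points $p\in C_j$.
\item If $p$ lies on a fixed curve, then the image of $W_p$ in $\LL^N/K$ has dimension at most $1$. If $p$ lies on two fixed curves, then $W_p\subset K$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Choose a linear functional that vanishes on $K$ but not on $V_j$, and apply it to the gradients of the coefficients of $f_j$. This gives a non-zero polynomial of degree less than $\deg f_j$ that vanishes at all the points in question. Now apply B\'ezout's theorem.

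2. The intersection of two fixed curves, and the singular locus of one, are finite sets defined over $\E_K$. Their points therefore have coordinates in $\E_K$, which means $W_p\subset K$. At a smooth point of a fixed curve, \eqref{eq:point} is a non-trivial linear relation between $\partial p_1$ and $\partial p_2$ modulo $K$.
\end{proof}

\begin{lemma}[Few intersection points]\label{lem:units}
Let $Z\subset C_j$ be finite, and let $B\subset[m]\setminus\{j\}$ satisfy $|B|\ge|Z|+d^2$. If $C_i\cap C_j\subset Z$ for all $i\in B$, then $V_j\subset\sum_{i\in B}V_i$.
\end{lemma}

\begin{proof}
Let $\widetilde C$ be the normalization of the projective closure of $C_j$. By the genus formula, at most $|Z|+\binom{d-1}2<|B|$ points of $\widetilde C$ lie over $Z$. For $i\in B$, the divisor of $f_i$ on $\widetilde C$ is $Z_i-(\deg f_i)H$. Here $Z_i$ is supported over $Z$, and $H$ is cut out by the line at infinity. Hence there are integers $e_i$, not all zero, with $\sum e_iZ_i=0$. Taking degrees gives $\sum e_i\deg f_i=0$. So $\prod f_i^{e_i}$ is a non-zero constant $\gamma$ on $\widetilde C$.

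Evaluate this function at a point at infinity of $C_j$. Only the leading forms are involved, so $\gamma$ is algebraic over $\C(v,v')$, and $\partial\gamma=0$.

Now put $K=\sum_{i\in B}V_i$. The polynomial
\[ \prod_{e_i>0}f_i^{e_i}-\gamma\prod_{e_i<0}f_i^{-e_i} \]
has coefficients in $\E_K$, is non-zero by unique factorization, and is divisible by $f_j$. Since $\E_K$ is algebraically closed, a scalar multiple of $f_j$ has coefficients in $\E_K$. The non-zero coefficient $F_j(v)$ of $f_j$ lies in $\E_K$, so all its coefficients do.
\end{proof}

\section{Algebraic Geometry of Lines}\label{sec:lines}

Let $\F$ be the algebraic closure of $\K(x_1,\dots,x_N)$, with $\partial_i=\partial/\partial x_i$. We regard $v\in\F^N$ as the direction of a line $x+tv$ through the generic point. The space $\F^N$ carries the Zariski topology of affine space over $\F$.

\subsection{Cones of directions}

For a subset $E\subset\F$, define
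\[ \cC(E)=\{v\in\F^N:\ D^bg(v)=0\text{ for all }g\in E\text{ and }b\ge1\}. \]
This is a closed cone. It consists of those $v$ for which the Taylor map with $\xi=tv$ fixes $E$, so it depends only on the field $\K(E)$. All components of a cone contain the origin, so the affine dimension theorem gives
\begin{equation}\label{eq:add}
\codim\cC(E\cup E')\le\codim\cC(E)+\codim\cC(E').
\end{equation}

\begin{lemma}[Choosing a direction]\label{lem:direction}
Let $c,M_0\ge0$ be integers, and let $\cC\subset\F^N$ be a non-empty closed set of codimension at most $c$. Suppose that non-zero polynomials $F_1,\dots,F_m\in S$ have transcendence degree greater than $c+M_0$. Then there is $v\in\cC$ such that $\rank\partial v\le c$ and $\prod_jF_j(x+tv)\in\F[t]$ has more than $M_0$ distinct roots.
\end{lemma}

\begin{proof}
We may assume that $\cC$ is irreducible of codimension $c'\le c$. Choose $N-c'$ coordinates onto which $\cC$ projects dominantly. Let $\cC^*$ be the set of $v\in\cC$ for which these coordinates lie in $\K$. Since $\K^{N-c'}$ is dense in $\F^{N-c'}$, the projection of $\cC^*$ is dense. So the closure of $\cC^*$ has dimension $N-c'$ and equals $\cC$. For $v\in\cC^*$, the matrix $\partial v$ has at most $c'$ non-zero rows.

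Suppose that no $v\in\cC^*$ gives more than $M_0$ roots. For each $v\in\cC^*$ we can then write
\[ F_j(x+tv)=F_j\cdot\prod_{l=1}^{M_0}(1-\beta_lt)^{e_{jl}}\qquad(j\in[m]), \]
with $\beta_l\in\F$ and integers $0\le e_{jl}\le\deg F_j$. The coefficient of $t$ gives $(\partial F_j)v/F_j=-\sum_le_{jl}\beta_l$. Hence the linear map $\Psi(v)=\big((\partial F_j)v/F_j\big)_{j\in[m]}$ sends $v$ into the column span of the matrix $(e_{jl})$.

There are finitely many such matrices. By density and irreducibility, $\Psi(\cC)$ lies in a single subspace of dimension at most $M_0$. The preimage of this subspace contains $\cC$, so it has codimension at most $c$. Thus $\rank\Psi\le c+M_0$, contradicting (D3).
\end{proof}

\subsection{A containment criterion}

\begin{lemma}\label{lem:flecnode}
Let $\B$ be a field of characteristic $0$ with $N$ commuting derivations. Let $g\in\B$, $w\in\B^N$ and $a\ge1$. For $b\ge0$, let $\omega_b$ be the row vector $D^{b+1}g(w,\dots,w,\,\cdot\,)$. Suppose that $D^bg(w)=0$ for $1\le b\le a$, and that $\omega_0,\dots,\omega_a$ are linearly dependent over $\B$. Then $D^bg(w)=0$ for all $b\ge1$.
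\end{lemma}

\begin{proof}
Put $g_b=D^bg(w)$ and $A=\partial w$. Then $\omega_bw=g_{b+1}$, and the product rule gives $\partial g_b=\omega_b+b\,\omega_{b-1}A$. Consequently,
\begin{equation}\label{eq:krylov}
g_1=\dots=g_n=0\quad\Longrightarrow\quad\omega_b=(-1)^b\,b!\;\omega_0A^b\ \text{ for }0\le b\le n.
\end{equation}
Taking $n=a$, we see that $\omega_0,\omega_0A,\dots,\omega_0A^a$ are dependent. So every $\omega_0A^n$ lies in the span of $\omega_0,\dots,\omega_{a-1}$. This span annihilates $w$, because $g_1=\dots=g_a=0$.

Now suppose $g_1=\dots=g_n=0$. By \eqref{eq:krylov}, $g_{n+1}=\omega_nw=(-1)^nn!\,\omega_0A^nw=0$. The lemma follows by induction.
\end{proof}

\subsection{Focal points}\label{sec:focal}

Fix $v\in\F^N$ such that $A=\partial v$ has rank at most $c$. Extend the derivations to $\B=\F(t)$ by $\partial t=0$, and put
\[ y=x+tv,\qquad Q=\det(\partial y)=\det(I+tA)\in\F[t]. \]
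Every minor of $I+tA$ has degree at most $c$ in $t$, and $Q(0)=1$. The roots of $Q$ in $\F$ are called \emph{focal}. There are at most $c$ of them.

\begin{lemma}\label{lem:focal}
Let $F\in S$ be irreducible, and let $p\in\F$ be a non-focal root of $F(y)\in\F[t]$. Then $p$ is a simple root. Moreover, $p$ is not a root of $G(y)$ for any $G\in S\setminus(F)$.
\end{lemma}

\begin{proof}
Put $q=x+pv\in\F^N$. The matrix $\partial q=I+pA+v\,\partial p$ is an invertible matrix plus a matrix of rank at most one. By (D3), $\trdeg\K(q)\ge N-1$. So the ideal of polynomials in $S$ vanishing at $q$ is a prime of height at most one, and it must be $(F)$. This proves the second statement.

It also shows that $(\partial F)(q)\ne0$. Hence $\partial(F(y))=(\partial F)(y)(I+tA)$ does not vanish at $t=p$. This would be impossible if $(t-p)^2$ divided $F(y)$.
\end{proof}

Define new derivations $\tilde\partial_1,\dots,\tilde\partial_N$ of $\B$ by $\tilde\partial g=(\partial g)(I+tA)^{-1}$. They satisfy $\tilde\partial y=I$ and $\tilde\partial t=0$, so they are the partial derivatives with respect to $y$. They commute, since a commutator is a combination of the $\tilde\partial_i$ that kills $y$. We write $\tilde D^b$ for the corresponding higher derivatives.

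\begin{lemma}\label{lem:chart}
Let $\alpha$ be a multi-index with $|\alpha|=b\ge1$.
\begin{enumerate}
\item If $g\in\F[t]$, then $Q^{2b-1}\tilde\partial^\alpha g$ is a polynomial in $t$ of degree at most $\deg g+(2b-1)c$.
\item If $g\in\B$ is regular at $t=0$, then so is $\tilde\partial^\alpha g$, and its value there is $\partial^\alpha(g(0))$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The entries of $A'=Q(I+tA)^{-1}$ are polynomials of degree at most $c$. This gives the case $b=1$. The inductive step follows from
\[ \tilde\partial(P/Q^e)=(Q\,\partial P-eP\,\partial Q)A'/Q^{e+2}. \]
2. The matrix $(I+tA)^{-1}$ is regular at $t=0$ with value $I$, and $\partial$ commutes with evaluation at $t=0$.
\end{proof}

\section{Shortening a Relation}\label{sec:key}

Fix $k\ge2$ and $d\ge1$, and put $a=2dk^3$.

\begin{proposition}\label{prop:key}
Let $F_1,\dots,F_m\in S$ be pairwise non-associate irreducible polynomials of degree at most $d$. Let $T_1,\dots,T_n$, with $2\le n\le k$, be non-zero scalar multiples of products of powers of the $F_j$. Assume that each $F_j$ divides some but not all of the $T_i$. Suppose that $\lambda_1,\dots,\lambda_n\in\F\setminus\{0\}$ and an integer $c\ge0$ satisfy
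\[ \sum_i\lambda_iT_i=0,\qquad\codim\cC(\lambda_1,\dots,\lambda_n)\le c,\qquad\trdeg(F_1,\dots,F_m)>(5dk^6+2)c. \]
Then there is a non-zero vector $\mu\in\F^n$, with at least one zero entry, such that
\[ \sum_i\mu_i\lambda_iT_i=0\qquad\text{and}\qquad\codim\cC(\mu_1,\dots,\mu_n)\le a^2. \]
\end{proposition}

The bound $a^2$ does not depend on $c$. This is what keeps the final rank bound polynomial in $k$.

\begin{proof}
Apply Lemma~\ref{lem:direction} with $M_0=(5dk^6+1)c$ to choose $v\in\cC(\lambda_1,\dots,\lambda_n)$. We use the notation of Section~\ref{sec:focal} for this $v$. Let $M$ be the number of distinct non-focal roots of $\prod_jF_j(y)$. Then $M>5dk^6c$. Put $\sigma=2M/k^3$, so that
\begin{equation}\label{eq:sigma}
a\sigma/4=dM\qquad\text{and}\qquad\sigma>5ac\ge4c(a+1).
\end{equation}
The Taylor map with $\xi=tv$ fixes each $\lambda_i$ and sends $T_i$ to $T_i(y)$. So the non-zero polynomials $P_i=\lambda_iT_i(y)\in\F[t]$ satisfy $\sum_iP_i=0$.

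\medskip\noindent\emph{Step 1: a gap among the syzygies.}
For an integer $l\ge0$, let $\cN_l\subset\B^n$ be the $\B$-span of the vectors
\begin{equation}\label{eq:gen}
(g_1P_1,\dots,g_nP_n)\quad\text{with}\quad g_i\in\F[t],\quad\deg g_i\le l\sigma,\quad\sum_ig_iP_i=0.
\end{equation}
These spaces increase with $l$, contain $(P_1,\dots,P_n)$, and have dimension at most $n-1$. Let $l$ be the least index with $\cN_{l+1}=\cN_l$, and call this space $\cN$. We claim that $\dim\cN\le n-2$.

Suppose not. Then $\dim\cN_e\ge e+1$ for $0\le e\le n-2$. So there are $n-1$ linearly independent syzygies $(g_1,\dots,g_n)$ of degrees at most $0,\sigma,\dots,(n-2)\sigma$. By Cramer's rule, $(P_1,\dots,P_n)$ is proportional to their vector of signed maximal minors. Writing $G=\gcd(P_1,\dots,P_n)$, we get $\deg(P_i/G)\le\binom{n-1}2\sigma$ for all $i$.

By Lemma~\ref{lem:focal}, a non-focal root of $F_j(y)$ is a root of $P_i$ exactly when $F_j$ divides $T_i$. It is therefore a root of some but not all of the $P_i$, and hence a root of some $P_i/G$. This gives $M\le k\binom{k-1}2\sigma<M$, a contradiction. The claim is proved.

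Thus the orthogonal complement $\cN^\perp\subset\B^n$, for the standard bilinear form, has dimension at least $2$. Choose a non-zero $\hat\mu\in\cN^\perp$ of minimal support. It has a zero entry. Divide $\hat\mu$ by an entry of least order at $t=0$, so that it is regular at $t=0$ and one entry equals $1$. Put $\mu=\hat\mu(0)$. Setting $t=0$ in $\sum\hat\mu_iP_i=0$ gives $\sum\mu_i\lambda_iT_i=0$. It remains to bound the codimension of $\cC(\mu_1,\dots,\mu_n)$.

\medskip\noindent\emph{Step 2: motions that preserve $\hat\mu$.}
Consider pairs $w,z\in\F[t]^N$ with
\begin{equation}\label{eq:deg}
\deg w\le\sigma/(4a),\qquad\deg z\le\sigma/4.
\end{equation}
Let $u,\varepsilon$ be new variables and put $\xi=Q^2(uw+\varepsilon z)$. We call $(w,z)$ \emph{admissible} if, for every $j$ and every non-focal root $p$ of $F_j(y)$,
\begin{equation}\label{eq:adm}
F_j(y+\xi)\big|_{t=p}=0\quad\text{in }\F[u,\varepsilon]/(\varepsilon^2).
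\end{equation}
Let $\cA=\B[u,\varepsilon]/(u^{a+1},\varepsilon^2)$. Let $\tau:\B\to\cA$ be the Taylor map of $\xi$ for the derivations $\tilde\partial$, so that $\tau(t)=t$ and $\tau(y)=y+\xi$. By the \emph{coefficients} of an element of $\cA$ we mean those of the monomials $u^b\varepsilon^{b'}$. We claim that
\begin{equation}\label{eq:inv}
\tau(\hat\mu)=\hat\mu\quad\text{for every admissible pair }(w,z).
\end{equation}

Define
\[ e(b,b')=b\Big(2c+\frac{\sigma}{4a}\Big)+b'\Big(2c+\frac\sigma4\Big). \]
By \eqref{eq:sigma}, $e(b,b')\le\sigma$ whenever $b\le a$ and $b'\le1$. Let $\cR\subset\cA$ be the subring of elements whose $u^b\varepsilon^{b'}$ coefficient is a polynomial in $t$ of degree at most $e(b,b')$, for all $b,b'$. Lemma~\ref{lem:chart}(1) gives the following.
\begin{itemize}
\item[$(*)$] For $g\in\F[t]$, the $u^b\varepsilon^{b'}$ coefficient of $\tau(g)-g$ is a polynomial divisible by $Q$, of degree at most $\deg g+e(b,b')$.
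\end{itemize}
In particular, $\tau(\F)\subset\cR$.

Next we show that $\tau(t-p)\in(t-p)\cR$ for every root $p$ of every $F_j(y)$. By the degree bound in $(*)$, it suffices to show that $\tau(t-p)$ vanishes at $t=p$. If $p$ is focal, this follows from the divisibility by $Q$ in $(*)$. If $p$ is not focal, then $F_j(y)=(t-p)U$ with $U(p)\ne0$, by Lemma~\ref{lem:focal}. The product $\tau(t-p)\,\tau(U)=F_j(y+\xi)$ vanishes at $t=p$ by \eqref{eq:adm}. At $t=p$, the factor $\tau(U)$ is $U(p)$ plus a nilpotent, so it is a unit. Hence $\tau(t-p)$ vanishes there.

Factoring $P_i$ over $\F$, we conclude that $\tau(P_i)=\rho_iP_i$ with $\rho_i\in\cR$. Take a generator $(g_iP_i)_i$ of $\cN_l$ as in \eqref{eq:gen}. Its image under $\tau$ is $(\tau(g_i)\rho_iP_i)_i$, whose entries sum to zero. The coefficients of $\tau(g_i)\rho_i$ are polynomials of degree at most $l\sigma+\sigma$. So every coefficient of the image lies in $\cN_{l+1}=\cN$.

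Choose a basis of $\cN$ consisting of such generators. Its image under $\tau$ lies in $\cN\otimes_\B\cA$ and agrees with the original basis modulo the nilpotent ideal $(u,\varepsilon)$. The image is therefore an $\cA$-basis of $\cN\otimes_\B\cA$. Since $\tau$ is a ring homomorphism, $\tau(\hat\mu)$ is orthogonal to this basis, and hence to $\cN$.

So each coefficient of $\tau(\hat\mu)-\hat\mu$ is a vector in $\cN^\perp$. It vanishes in every position where $\hat\mu$ is $0$ or $1$. By minimality of the support of $\hat\mu$, it is zero. This proves \eqref{eq:inv}.

\medskip\noindent\emph{Step 3: two dimension counts.}
We may assume that $N\ge a^2$, as otherwise there is nothing to prove. Let $L\subset\F^N$ be any linear subspace of dimension $a^2$.

Expand \eqref{eq:adm}. The constant term is zero. The coefficients of $u,\dots,u^d$ are homogeneous polynomials of positive degree in the coefficients of $w$. The coefficients of $\varepsilon,u\varepsilon,\dots,u^{d-1}\varepsilon$ are linear in $z$. Each of the $M$ non-focal roots belongs to just one $F_j$. Hence admissibility of $(w,0)$ is a system of at most $dM$ homogeneous equations in $w$. Given a solution $w$, admissibility of $(w,z)$ is a system of at most $dM$ homogeneous linear equations in $z$.

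The vectors $w\in L\otimes_\F\F[t]$ satisfying \eqref{eq:deg} form an $\F$-space of dimension greater than $a^2\cdot\sigma/(4a)=dM$. Since $\F$ is algebraically closed, there is a non-zero such $w$ with $(w,0)$ admissible. Fix it.

Let $g$ be an entry of $\hat\mu$, and put $\omega_b=\tilde D^{b+1}g(w,\dots,w,\,\cdot\,)$. The coefficients of $u^b$ and $u^b\varepsilon$ in \eqref{eq:inv} give
\[ \tilde D^bg(w)=0\quad(1\le b\le a),\qquad\qquad\omega_bz=0\quad(0\le b\le a), \]
the latter for every $z$ such that $(w,z)$ is admissible.

Suppose that $\omega_0,\dots,\omega_a$ were independent over $\B$. Choose $a+1$ coordinates on which they form an invertible matrix. The vectors $z$ supported on these coordinates and satisfying \eqref{eq:deg} form an $\F$-space of dimension greater than $(a+1)\sigma/4>dM$. So some non-zero such $z$ makes $(w,z)$ admissible, contradicting invertibility. Thus $\omega_0,\dots,\omega_a$ are dependent, and Lemma~\ref{lem:flecnode} gives
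\[ \tilde D^bg(w)=0\qquad\text{for all }b\ge1. \]

\medskip\noindent\emph{Step 4: specializing to $t=0$.}
The last equations are homogeneous in $w$. So they still hold after dividing $w$ by the largest power of $t$ that divides it. Now set $t=0$ and use Lemma~\ref{lem:chart}(2). We obtain a non-zero vector of $L$ that lies in $\cC(\mu_1,\dots,\mu_n)$.

This closed cone therefore meets every subspace of dimension $a^2$ non-trivially. A closed cone of codimension at least $a^2$ meets a general such subspace only at the origin. Hence $\codim\cC(\mu_1,\dots,\mu_n)<a^2$.
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{Proof of the Sylvester-Gallai theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sg}]
By Lemma~\ref{lem:span}, it suffices to bound the transcendence degree. The forms are defined over a countable algebraically closed subfield of $\K$, and this subfield embeds in $\C$. The hypotheses and the conclusion are invariant under extension of algebraically closed fields and under adding variables. So we may assume $\K=\C$ and $N\ge3$, and use the notation of Section~\ref{sec:planes}. If $i$ is a partner of $j$, then every point of $C_i\cap C_j$ lies on a third curve.

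Put $\Delta=\delta(m-1)$. If $\Delta<52d^2$, the bound $\trdeg(\cF)\le m$ suffices. So assume $\Delta\ge52d^2$, and put $\kappa=\Delta/(250d^4)$.

\medskip\noindent\emph{Step 1: choosing a subspace.}
For subspaces $K\subset\LL^N$, define the potential
\[ \Phi(K)=\sum_{j=1}^m\dim(V_j\cap K)-\kappa\dim K. \]
Among the maximizers of $\Phi$, choose $K$ of largest dimension. Since $\Phi(K)\ge\Phi(0)=0$ and $m\le2\Delta/\delta$, we have
\[ \dim K\le md^2/\kappa\le500d^6/\delta. \]
Let $J$ be the set of indices of curves that are not fixed with respect to $K$. By \eqref{eq:trdeg}, it suffices to show that $J$ is empty. Suppose that it is not.

We use bars for images in $\LL^N/K$. If $K'\supsetneq K$, then $\Phi(K')<\Phi(K)$. This says that
\[ \sum_j\dim(\overline V_j\cap\overline{K'})<\kappa\dim\overline{K'}. \]
The field $\LL$ is algebraically closed, of characteristic $0$ and of the cardinality of the continuum, so we may identify it abstractly with $\C$. Lemma~\ref{lem:scaling} then gives an inner product on $\LL^N/K$ for which the orthogonal projections $\Pi_j$ onto $\overline V_j$ satisfy $\sum_j\Pi_j\preceq\kappa I$. Therefore
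\begin{equation}\label{eq:trace}
\sum_{i,j\in J}\tr(\Pi_i\Pi_j)\le\kappa d^2|J|.
\end{equation}

\medskip\noindent\emph{Step 2: counting incidences.}
Let $p$ be a point lying on at least three curves. Say that $j\in J$ is \emph{live} at $p$ if $p\in C_j$ and $\nu_j(p)\notin K$, and \emph{dead} at $p$ if $p\in C_j$ and $\nu_j(p)\in K$. Let $n_p$ and $n_p'$ be the numbers of live and dead indices. Call $p$ \emph{bad} if $n_p\le2n'_p$, and \emph{good} otherwise. By Lemma~\ref{lem:fixed}(1),
\begin{equation}\label{eq:bad}
\#\{(j,p):j\in J,\ p\in C_j\text{ is bad}\}\le3\sum_pn'_p\le3d^2|J|.
\end{equation}

Let $p$ be good. Then $n_p\ge1$, so $\overline W_p\ne0$. By Lemma~\ref{lem:fixed}(2), at most one fixed curve passes through $p$. The total number of curves through $p$ is thus at most $n_p+n'_p+1\le2n_p$. If $n_p\le2$, then $n'_p=0$. Since $p$ lies on three curves, this forces $n_p=2$ and a fixed curve through $p$, so $\dim\overline W_p=1$. In all cases, then, $n_p\ge\frac32\dim\overline W_p$.

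For each live $j$, let $u_j\in\overline V_j\cap\overline W_p$ be a unit vector in the direction of $\overline{\nu_j(p)}$. The Gram matrix of these vectors has trace $n_p$ and rank at most $\dim\overline W_p$. Also $|\langle u_i,u_j\rangle|^2\le\tr(\Pi_i\Pi_j)$. Hence
\[ \sum_{i\ne j\text{ live at }p}\tr(\Pi_i\Pi_j)\ \ge\ \sum_{i\ne j}|\langle u_i,u_j\rangle|^2\ \ge\ \frac{n_p^2}{\dim\overline W_p}-n_p\ \ge\ \frac{n_p^2}{6}. \]
Two curves share at most $d^2$ points. Summing over the good points and using \eqref{eq:trace}, we get
\begin{equation}\label{eq:good}
\#\{(j,i):i\ne j,\ C_i\cap C_j\text{ contains a good point}\}\le\sum_{p\text{ good}}4n_p^2\le24\kappa d^4|J|.
\end{equation}

Apply Markov's inequality to \eqref{eq:bad} and \eqref{eq:good}. We find $J'\subset J$ with $|J'|\ge|J|/2$ such that, for each $j\in J'$:
\begin{itemize}
\item the curve $C_j$ has at most $12d^2$ bad points;
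\item at most $96\kappa d^4<\Delta/2$ other curves meet $C_j$ in a good point.
\end{itemize}
So each $j\in J'$ has a set $A_j$ of at least $\Delta/2$ partners whose curves meet $C_j$ only in bad points. By Lemma~\ref{lem:units}, $V_j\subset\sum_{i\in B}V_i$ for every set $B$ with $|B\cap A_j|\ge13d^2$.

\medskip\noindent\emph{Step 3: increasing the potential.}
Form a random set $B\subset[m]$ by including each index independently with probability $\pi=52d^2/\Delta\le1$. Put $K'=K+\sum_{i\in B}V_i$. Only indices in $J$ enlarge $K$, so the expected value of $\dim K'-\dim K$ is at most $\pi d^2|J|$.

For $j\in J'$, the variable $|B\cap A_j|$ is binomial with mean at least $26d^2$. By Chebyshev's inequality, it is at least $13d^2$ with probability at least $1/2$. In that event $V_j\subset K'$, so $\dim(V_j\cap K')>\dim(V_j\cap K)$. The expected value of $\Phi(K')-\Phi(K)$ is therefore at least
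\[ \frac{|J|}4-\kappa\pi d^2|J|=\Big(\frac14-\frac{52}{250}\Big)|J|>0. \]
This contradicts the choice of $K$.
\end{proof}

\subsection{Proof of the rank bound}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We may pass to the algebraic closure of the field. Let $T_1+\dots+T_k=0$ be a simple and minimal identity. All $T_i$ are non-zero, by minimality. Let $\cF$ be the set of irreducible factors of the $T_i$, up to scalars. Each $f_{ij}$ lies in $\K[\cF]$. By Lemma~\ref{lem:span}, it suffices to show that $\trdeg(\cF)\le20d^3k^{14}$.

For a field $\K\subset\E\subset\F$, let $r(\E)\ge1$ be the dimension over $\E$ of the $\E$-span of $T_1,\dots,T_k$ in $\F$. Recall that $a=2dk^3$. Among all such fields satisfying
\begin{equation}\label{eq:budget}
\codim\cC(\E)\le(k-1-r(\E))\,a^2,
\end{equation}
choose one with $r(\E)$ least. There is such a field, since $\K$ satisfies \eqref{eq:budget}. Put $c=(k-2)a^2$, so that $\codim\cC(\E)\le c$.

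Call $I\subset[k]$ \emph{minimally dependent} if $(T_i)_{i\in I}$ is linearly dependent over $\E$ and every proper subfamily is independent. For such an $I$, let $\cF_I$ be the set of $F\in\cF$ whose multiplicity in $T_i$ is not the same for all $i\in I$. We claim that
\begin{equation}\label{eq:circuit}
\trdeg(\cF_I)\le(5dk^6+2)c.
\end{equation}

Suppose not. There is a relation $\sum_{i\in I}\lambda_iT_i=0$ with all $\lambda_i\in\E\setminus\{0\}$. Divide the $T_i$, $i\in I$, by their greatest common divisor, and apply Proposition~\ref{prop:key} to the factors $\cF_I$. Let $\E'$ be generated over $\E$ by the entries of the resulting vector $\mu$. A proper subfamily of $(T_i)_{i\in I}$ was independent over $\E$ and is dependent over $\E'$, so $r(\E')<r(\E)$. By \eqref{eq:add}, $\codim\cC(\E')\le\codim\cC(\E)+a^2$. Thus $\E'$ satisfies \eqref{eq:budget}, contradicting the choice of $\E$. This proves \eqref{eq:circuit}.

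Form a graph on $[k]$ by joining two indices when they lie in a common minimally dependent set. Every $\E$-linear relation among the $T_i$ is a sum of relations supported on minimally dependent sets. Applying this to $\sum T_i=0$, we see that the subsum over each connected component vanishes. Since the identity is minimal, the graph is connected.

Choose a spanning tree, and for each of its $k-1$ edges a minimally dependent set containing both ends. Since the identity is simple, the multiplicity of each $F\in\cF$ changes across some edge of the tree. So $\cF$ is covered by $k-1$ of the sets $\cF_I$. By \eqref{eq:circuit},
\[ \trdeg(\cF)\le(k-1)(5dk^6+2)(k-2)\cdot4d^2k^6\le20d^3k^{14}.\qedhere \]
\end{proof}

Corollary~\ref{cor:pit} follows by taking $r=20d^3k^{14}+1$ in the theorem of \cite{BMS13} quoted in the introduction.

\begin{thebibliography}{GOSSS26}
\small
\bibitem[Bar98]{Bar98} F. Barthe. On a reverse form of the Brascamp-Lieb inequality. \emph{Invent. Math.} 134, 1998.
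\bibitem[BCCT08]{BCCT08} J. Bennett, A. Carbery, M. Christ, T. Tao. The Brascamp-Lieb inequalities: finiteness, structure and extremals. \emph{Geom. Funct. Anal.} 17, 2008.
\bibitem[BDWY11]{BDWY11} B. Barak, Z. Dvir, A. Wigderson, A. Yehudayoff. Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes. STOC 2011.
\bibitem[BM86]{BM86} W. D. Brownawell, D. W. Masser. Vanishing sums in function fields. \emph{Math. Proc. Cambridge Philos. Soc.} 100, 1986.
\bibitem[BMS13]{BMS13} M. Beecken, J. Mittmann, N. Saxena. Algebraic independence and blackbox identity testing. \emph{Inform. and Comput.} 222, 2013. arXiv:1102.2789.
\bibitem[BR21]{BR21} R. Beheshti, E. Riedl. Linear subspaces of hypersurfaces. \emph{Duke Math. J.} 170, 2021.
\bibitem[DDS21]{DDS21} P. Dutta, P. Dwivedi, N. Saxena. Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits. CCC 2021.
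\bibitem[DGOS18]{DGOS18} Z. Dvir, A. Garg, R. Oliveira, J. Solymosi. Rank bounds for design matrices with block entries and geometric applications. \emph{Discrete Analysis}, 2018.
\bibitem[DH16]{DH16} Z. Dvir, G. Hu. Sylvester-Gallai for arrangements of subspaces. \emph{Discrete Comput. Geom.} 56, 2016.
\bibitem[DSW14]{DSW14} Z. Dvir, S. Saraf, A. Wigderson. Improved rank bounds for design matrices and a new proof of Kelly's theorem. \emph{Forum Math. Sigma} 2, 2014.
\bibitem[For02]{For02} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem[G14]{G14} A. Gupta. Algebraic geometric techniques for depth-4 PIT \& Sylvester-Gallai conjectures for varieties. ECCC TR14-130, 2014.
\bibitem[GOS22]{GOS22} A. Garg, R. Oliveira, A. K. Sengupta. Robust radical Sylvester-Gallai theorem for quadratics. arXiv:2203.05532.
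\bibitem[GOS25a]{GOS25a} A. Garg, R. Oliveira, A. K. Sengupta. Uniform bounds on product Sylvester-Gallai configurations. SoCG 2025.
\bibitem[GOS25b]{GOS25b} A. Garg, R. Oliveira, A. K. Sengupta. Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein-Kelly theorem. arXiv:2504.14729.
\bibitem[GOSSS26]{GOSSS26} A. Garg, R. Oliveira, A. K. Sengupta, N. Shalmon, A. Shpilka. Rank bounds and polynomial-time PIT for $\Sigma^k\Pi\Sigma\Pi^2$ circuits. CCC 2026. ECCC TR26-084.
\bibitem[K86]{K86} L. M. Kelly. A resolution of the Sylvester-Gallai problem of J.-P. Serre. \emph{Discrete Comput. Geom.} 1, 1986.
\bibitem[KS09]{KS09} N. Kayal, S. Saraf. Blackbox polynomial identity testing for depth 3 circuits. FOCS 2009.
\bibitem[KST26]{KST26} N. Kaplan, A. Shpilka, Y. Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106.
\bibitem[Lan99]{Lan99} J. M. Landsberg. Is a linear space contained in a submanifold? On the number of derivatives needed to tell. \emph{J. Reine Angew. Math.} 508, 1999.
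\bibitem[OS22]{OS22} R. Oliveira, A. K. Sengupta. Radical Sylvester-Gallai theorem for cubics. FOCS 2022.
\bibitem[OS24]{OS24} R. Oliveira, A. K. Sengupta. Strong algebras and radical Sylvester-Gallai configurations. STOC 2024. arXiv:2310.03993.
\bibitem[PS21]{PS21} S. Peleg, A. Shpilka. Polynomial time deterministic identity testing algorithm for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein-Kelly type theorem for quadratic polynomials. STOC 2021.
\bibitem[PS22]{PS22} S. Peleg, A. Shpilka. Robust Sylvester-Gallai type theorem for quadratic polynomials. arXiv:2202.04932.
\bibitem[PY08]{PY08} J. V. Pereira, S. Yuzvinsky. Completely reducible hypersurfaces in a pencil. \emph{Adv. Math.} 219, 2008.
\bibitem[S20]{S20} A. Shpilka. Sylvester-Gallai type theorems for quadratic polynomials. \emph{Discrete Analysis}, 2020.
\bibitem[SS13]{SS13} N. Saxena, C. Seshadhri. From Sylvester-Gallai configurations to rank bounds: improved blackbox identity test for depth-3 circuits. \emph{J. ACM} 60, 2013.
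\bibitem[Vol85]{Vol85} J. F. Voloch. Diagonal equations over function fields. \emph{Bol. Soc. Brasil. Mat.} 16, 1985.
\end{thebibliography}

\appendix
\section{Auxiliary results}

The first lemma is the faithful substitution argument of \cite{BMS13}. The second is a form of the scaling results in \cite{Bar98,For02,BCCT08}.

\begin{lemma}\label{lem:span}
Let $\cF\subset S$ be a set of polynomials of degree at most $d$, with transcendence degree $r$. Then $\dim\spn_\K(\cF)\le\binom{r+d}d\le(r+1)^d$.
\end{lemma}

\begin{proof}
By (D3), some $r\times r$ Jacobian minor of $\cF$ is non-zero. Substitute constants for the other $N-r$ variables, keeping this minor non-zero. The image of the domain $\K[\cF]$ still has transcendence degree $r$, so the substitution is injective on $\K[\cF]$. It maps $\cF$ to polynomials of degree at most $d$ in $r$ variables.
\end{proof}

\begin{lemma}\label{lem:scaling}
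Let $Y_1,\dots,Y_m$ be subspaces of $\C^n$. Suppose that $\sum_j\dim(Y_j\cap U)<\kappa\dim U$ for every non-zero subspace $U$. Then there is a Hermitian inner product on $\C^n$ for which the orthogonal projections $\Pi_j$ onto $Y_j$ satisfy $\sum_j\Pi_j\preceq\kappa I$.
\end{lemma}

\begin{proof}
Let $H_0$ be the standard inner product. For positive definite Hermitian forms $H\preceq H_0$, put
\[ \psi(H)=\sum_j\log\det(H|_{Y_j})-\kappa\log\det H, \]
where determinants are taken in $H_0$-orthonormal bases. We first show that $\psi$ attains its infimum.

Take a minimizing sequence. Diagonalize each member in an $H_0$-orthonormal basis, with eigenvalues $e^{-t_i}$, where $t_1\ge\dots\ge t_n\ge t_{n+1}:=0$. Pass to a subsequence along which the bases converge, and let $U_i$ be the span of the first $i$ vectors of the limit basis. Let $B_j$ be the set of $i$ with $Y_j\cap U_i\ne Y_j\cap U_{i-1}$.

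In the limit basis, the projection of $Y_j$ onto the coordinates in $B_j$ is invertible. Its determinant therefore stays away from zero far along the subsequence. The Cauchy-Binet formula gives $\log\det(H|_{Y_j})\ge-\sum_{i\in B_j}t_i-O(1)$. Summing by parts,
\[ \psi(H)\ge\sum_{i=1}^n(t_i-t_{i+1})\Big(\kappa i-\sum_j\dim(Y_j\cap U_i)\Big)-O(1)\ge\eta\,t_1-O(1) \]
for some $\eta>0$. So $t_1$ is bounded along the subsequence, and a limit point $H$ is a minimizer.

Use $H$ as the inner product, and let $u$ be a unit vector. For $0\le\epsilon<1$, the form $H_\epsilon=H-\epsilon|\langle\cdot,u\rangle|^2$ is positive definite and at most $H_0$. Therefore
\[ 0\le\psi(H_\epsilon)-\psi(H)=\sum_j\log\big(1-\epsilon\|\Pi_ju\|^2\big)-\kappa\log(1-\epsilon). \]
Dividing by $\epsilon$ and letting $\epsilon\to0$ gives $\sum_j\|\Pi_ju\|^2\le\kappa$.
\end{proof}

\end{document}
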